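\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=3cm,a4paper]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\RR}{\mathcal R}
\newcommand{\UU}{\mathcal U}
\newcommand{\VV}{\mathcal V}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\ka}{\kappa}
\newcommand{\les}{\lesssim}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\lmax}{\lambda_{\max}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title[3D multi-species Euler--Maxwell system]{Scattering for the 3D Euler--Maxwell system with any number of species}
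\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the undamped 3D Euler--Maxwell system for any finite number of charged fluids with pairwise distinct sound speeds. We prove that small irrotational perturbations of a constant equilibrium are global and scatter. The data belong to a Sobolev space with three angular derivatives and no spatial weight. Global existence was known for two fluids, for localized data and a restricted range of parameters \cite{GIP}. The condition on the sound speeds cannot be dropped.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
A plasma made of $S\ge2$ compressible charged fluids is described by the Euler--Maxwell system on $\R^{1+3}$,
\begin{equation}\label{EM}
\begin{split}
&\p_tN_s+\dv(N_sV_s)=0,\\
&m_s(\p_tV_s+V_s\cdot\nabla V_s)+N_s^{-1}\nabla\mathsf p_s(N_s)=e_s(E+V_s\times B),\qquad 1\le s\le S,\\
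&\p_tE-\curl B=-\textstyle\sum_se_sN_sV_s,\qquad \p_tB+\curl E=0.
\end{split}
\end{equation}
The species $s$ has density $N_s$, velocity $V_s$, mass $m_s>0$, charge $e_s\ne0$ and a smooth pressure law with $\mathsf p_s'>0$. We perturb an equilibrium $N_s=\bar N_s>0$, $V_s=E=B=0$, with $\sum_se_s\bar N_s=0$. Its sound speeds are
\[c_s=\big(\mathsf p_s'(\bar N_s)/m_s\big)^{1/2}.\]
We impose Gauss's law and the usual irrotationality condition,
\begin{equation}\label{con}
\dv E=\textstyle\sum_se_sN_s,\qquad m_s\curl V_s+e_sB=0\quad(1\le s\le S).
\end{equation}
Both are preserved by the flow, the second because $\varpi=m_s\curl V_s+e_sB$ solves $\p_t\varpi=\curl(V_s\times\varpi)$.

In a neutral gas, arbitrarily small irrotational data can form singularities \cite{Sid}. Y. Guo \cite{YG} discovered that the dispersion created by the electric field prevents this for the electron Euler--Poisson system. Other one-fluid models were treated in \cite{GP,GM,IP,GMP}; see also \cite{Deng} for Klein--Gordon systems with several speeds. The closest result to ours is due to Y. Guo, Ionescu and Pausader \cite{GIP}. They proved global existence for \eqref{EM}--\eqref{con} with $S=2$ and small data in a weighted space. They assume that the mass ratio per charge is at most $10^{-3}$, that the temperature ratio is in $[1,100]$, and that the speed of light is at least $\sqrt6$ times the electron sound speed. These conditions enter their study of the dispersion relations, on which a classification of the space-time resonances is based. They also remark that an approach without weights appears very difficult, because of the loss of derivatives and of these resonances \cite[Section 1.3]{GIP}. The recent theory for quasilinear flows with nonlocalized data \cite{IT,IPT} concerns nonlinearities that are effectively cubic. We know of no global result for $S\ge3$.

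Our purpose is to remove the weights and the restrictions on the parameters and on $S$. We start from an idea that Z. Guo, Hani and Nakanishi \cite{GHN} used for the Gross--Pitaevskii equation, following \cite{GN,GLNW,Guo}: for quadratic terms in 3D, angular regularity can replace spatial decay. Put $a_s=(m_s\bar N_s)^{1/2}$ and
\[n_s=a_sc_s(N_s/\bar N_s-1),\qquad v_s=a_sV_s,\qquad U=\big((n_s),(v_s),E,B\big).\]
Let $\p_tU=LU$ be the linearization of \eqref{EM}. With the rotation fields $\Omega=x\times\nabla$, define
\[\norm f_{H^{k,3}}=\sum_{|\beta|\le3}\norm{\Omega^\beta f}_{H^{k-|\beta|}(\R^3)}.\]

\begin{thm}\label{main}
Assume that $c_1,\dots,c_S$ are pairwise distinct. There is $\delta>0$ with the following property. If $U_0$ satisfies \eqref{con} and $\norm{U_0}_{H^{16,3}}\le\delta$, then \eqref{EM} has a unique global solution $U\in C(\R;H^{16})$ with $U(0)=U_0$, and
\[\sup_{t\in\R}\norm{U(t)}_{H^{16,3}}\les\norm{U_0}_{H^{16,3}}.\]
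Moreover, there are $U_\pm\in H^{16,3}$ such that
\[\lim_{t\to\pm\infty}\norm{U(t)-e^{tL}U_\pm}_{H^{15,3}}=0.\]
\end{thm}

Call $U_0$ radial if the $N_s$ are radial functions, the $V_s$ and $E$ are radial vector fields, and $B=0$. Such data are irrotational, and their $H^{16,3}$ and $H^{16}$ norms are comparable. This gives the following special case.

\begin{thm}
Assume that $c_1,\dots,c_S$ are pairwise distinct. Every radial $U_0$ that satisfies Gauss's law and is small in $H^{16}$ gives a global solution, which scatters in $H^{15}$.
\end{thm}

\begin{rem}
The condition on the sound speeds cannot be dropped. Let $S=2$, $\mathsf p_s(N)=C_sN^\gamma$ with $\gamma>1$, and $c_1=c_2$. Then $N_s=\bar N_s\varrho$, $V_s=V$, $E=B=0$ solves \eqref{EM} whenever $(\varrho,V)$ solves the isentropic Euler equations with this exponent and sound speed. Take $V(0)=0$ and $\varrho(0)=1+\e\varphi$, where $\varphi$ is smooth, positive in the unit ball and zero outside. By \cite[Theorem 2]{Sid}, the $C^1$ solution has a finite life span for every $\e>0$. So for two fluids with a common adiabatic exponent, small data global existence holds if and only if $c_1\ne c_2$.
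\end{rem}

\begin{rem}
The space $H^{16,3}$ contains the Schwartz class and also Coulomb tails. Thus, unlike in \cite{GIP}, the perturbation may carry a net charge. On the other hand, the norm of \cite{GIP} does not require three angular derivatives, and it yields a pointwise decay rate, which we do not claim.
\end{rem}

The proof uses no information on resonances away from zero frequency. It has three ingredients.

(1) \emph{A gain over the wave equation.} A free wave with angular regularity has size $|x|^{-1}$, uniformly in time. Keel, Smith and Sogge \cite{KSS} combined this with local energy estimates to get almost global existence for quadratic wave equations. To remove their logarithm we need spherically averaged Strichartz estimates that fail for the wave equation. The estimates of \cite{GHN} in this range require $\om'\om''>0$ for nonradial data, whereas $S-1$ of our dispersion relations $\om$ have inflection points. In Section 3 we obtain a power gain, with no angular loss, for every increasing analytic semialgebraic $\om$ with $\om'>0$ that is not affine.

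(2) \emph{The loss of derivatives.} The gain makes $\sup_t\sup_{|x|=r}|U|$ integrable in $r$. We build a Morawetz multiplier from this maximal function, and close the energy estimate without an $L^1_tL^\infty_x$ bound. The pairing of smoothing with maximal estimates goes back to Kenig, Ponce and Vega \cite{KPV}. General radial weights appear in \cite{BRV}, and multipliers for quasilinear local energy estimates in \cite{MS}.

(3) \emph{Zero frequency.} Here two of the branches have vanishing group velocity, and the estimates degenerate. A null structure compensates for this except in one interaction, which is of Zakharov type. For it we use a normal form argument as in \cite{GN}, written as a modulation decomposition in the spaces of \cite{KT,HHK}.

\subsection{Notations and definitions}
Implicit constants may depend on the parameters in \eqref{EM}. We write $r=|x|$, $\rho=|\xi|$, $D=\sqrt{-\Delta}$, $\langle\la\rangle=1+\la$ and $[\la]=\max(\la,\la^{-1})$. The space $L^2_\la$ consists of the $L^2$ functions with Fourier support in $\la/2\le|\xi|\le2\la$. The radial Littlewood--Paley operators are $P_\la:L^2\to L^2_\la$, $\la\in2^{\mathbb Z}$.

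The symbols $\p$ and $\p^\alpha$ denote spatial derivatives, and $\Omega^\beta$ is any product of $|\beta|$ components of $\Omega$. The generators of rotations are $\Gamma_if=\Omega_if$ on scalars and $\Gamma_iY=\Omega_iY-\mathbf e_i\times Y$ on vector fields. They commute with $\nabla$, $\dv$ and $\curl$. Since $\Gamma-\Omega$ is constant and $[\Omega,\p]$ is again a derivative, we may replace $\Omega$ by $\Gamma$ and reorder the derivatives in the norms below.

For $0\le j\le3$, define a function of $r$ by
\[|f|_j(r)=\sum_{|\beta|\le j}\norm{(\Omega^\beta f)(r\,\cdot)}_{L^2(\mathbb S^2)}.\]
The embeddings $H^2(\mathbb S^2)\subset L^\infty$ and $H^1(\mathbb S^2)\subset L^4$ give
\begin{equation}\label{alg}
\sup_{|x|=r}|f|\les|f|_3,\qquad|fg|_j\les|f|_3|g|_j,\qquad\big|[\Omega^\beta,f]g\big|_0\les|f|_3|g|_{|\beta|-1},
\end{equation}
where $1\le|\beta|\le3$. Functions of $r$ are viewed as radial functions on $\R^3$, and $\norm u_{L^q_tL^p_xL^2_\sigma}=\norm{\,|u|_0}_{L^q_tL^p_x}$.

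We call $\om:(0,\infty)\to\R$ \emph{admissible} if it is real analytic and semialgebraic, $\om'>0$, and $\om''\not\equiv0$.

\section{Diagonalization and null structure}

Order the species so that $c_1<\dots<c_S$. Put $\ka_s=e_sa_s/m_s\ne0$ and $y_s=n_s/c_s$, and let $\ka,y\in\R^S$ be the corresponding vectors. Define $g_s$ by
\[a_s\int_{\bar N_s}^{N_s}\frac{\mathsf p_s'(z)}{m_sz}\,dz=c_sn_s+g_s(n_s),\]
so that $g_s(0)=g_s'(0)=0$. We need three forms of the system. The index $s$ is omitted when it is fixed.

First, with $D_t=\p_t+V\cdot\nabla$, the system \eqref{EM} reads
\begin{equation}\label{sym}
\begin{split}
&D_tn+(c+n/a)\dv v=0,\qquad D_tv+(c+g'(n))\nabla n=\ka_s(E+V\times B),\\
&\p_tE-\curl B+\sum_s\ka_sv_s=-\sum_s\frac{\ka_s}{a_sc_s}n_sv_s,\qquad\p_tB+\curl E=0.
\end{split}
\end{equation}
It is symmetrized by the diagonal matrix $A_0(U)$ which equals $(c+g'(n))/(c+n/a)$ on each $n_s$ and $1$ elsewhere. The constraints \eqref{con} are linear:
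\[U\in\HH:=\{U\in L^2:\ \dv E=\ka\cdot y,\ \ \curl v_s=-\ka_sB\ \text{ for all }s\}.\]

Second, irrotationality gives $V\cdot\nabla v-\ka_sV\times B=\nabla|v|^2/(2a)$. Hence
\begin{equation}\label{eqU}
\p_tU=LU+\NN(U),
\end{equation}
where, in the order $(n_s,v_s,E,B)$,
\begin{align*}
LU&=\Big(-c_s\dv v_s,\ \ -c_s\nabla n_s+\ka_sE,\ \ \curl B-\sum_s\ka_sv_s,\ \ -\curl E\Big),\\
\NN(U)&=\Big(-\frac{\dv(n_sv_s)}{a_s},\ \ -\nabla\Big(\frac{|v_s|^2}{2a_s}+g_s(n_s)\Big),\ \ -\sum_s\frac{\ka_s}{a_sc_s}n_sv_s,\ \ 0\Big).
\end{align*}
The operator $L$ is skew-adjoint. Only the $E$-component of $\NN$ is not a derivative.

Third, let $\RR$ denote any finite sum of terms $G(U)U\p U$ and $G(U)\p U\p U$ with $G$ smooth. By \eqref{sym},
\begin{align*}
D_t^2n&=(c+n/a)(c+g'(n))\Delta n-c\ka_s\dv E+\RR,\\
D_t^2n&=\p_t^2n+2V\cdot\nabla\p_tn+V^iV^k\p_i\p_kn+\RR,
\end{align*}
and $\p_t^2B=\Delta B-|\ka|^2B+\RR$. So $\Phi=(y,B)$ solves
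\begin{equation}\label{wave}
\p_t^2\Phi-\mathbf C\Delta\Phi+\mathbf K\Phi=\sum_{i,k=0}^3h^{ik}(U)\p_i\p_k\Phi+\RR,\qquad\p_0=\p_t.
\end{equation}
Here $\mathbf C=C\oplus I_3$ with $C=\operatorname{diag}(c_s^2)$, and $\mathbf K=\ka\ka^T\oplus|\ka|^2I_3$. The matrices $h^{ik}=h^{ki}$ are diagonal, $h^{ik}(0)=0$, and $h^{00}=0$. Note also that $\p_t\Phi$ has the form $G(U)\p U$.

\begin{lem}\label{diag}
There are admissible functions $\om_0,\dots,\om_S$ and mutually orthogonal Fourier projections $\Pi_\iota$, $\iota=(j,\pm)$, whose sum is the projection onto $\HH$. They commute with $\Gamma$, and
\[L\Pi_\iota=\Pi_\iota L=i\om_\iota(D)\Pi_\iota,\qquad\om_{(j,\pm)}=\pm\om_j.\]
Moreover, let $Y$ be in the range of $\Pi_{(j,\pm)}(\xi)$.

\emph{(1) Acoustic branches, $1\le j\le S-1$.} We have $c_j\rho<\om_j<c_{j+1}\rho$ and $\om_j'\sim1$. The $E$-component of $Y$ is $O(\rho|Y|)$.

\emph{(2) Optical branches, $j=0,S$.} We have $\om_j=|\ka|+O(\rho^2)$ and $\om_j'\sim\min(1,\rho)$. The $n$-components of $Y$ are $O(\rho|Y|)$.
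\end{lem}

\begin{proof}
For $\xi\ne0$, the fibre of $\HH$ is the orthogonal sum of two subspaces that are invariant under the symbol of $L$. On the transverse one, $n=0$ and $v_s,E,B\perp\xi$. There $L^2=-\om_0^2$ with $\om_0^2=\rho^2+|\ka|^2$. On the longitudinal one, $B=0$ and $v_s,E\parallel\xi$. It has dimension $2S$, and in the coordinates $(y,\p_ty)$ the linear flow is
\[\p_t^2y+(\rho^2C+\ka\ka^T)y=0.\]
The eigenvalues $\om_1^2,\dots,\om_S^2$ of this matrix are the roots of
\begin{equation}\label{sec}
\sum_s\frac{\ka_s^2}{\om^2-c_s^2\rho^2}=1.
\end{equation}
They satisfy $c_1\rho<\om_1<c_2\rho<\dots<c_S\rho<\om_S$. They are semialgebraic, and analytic because they are simple. Let $\Pi_{(0,\pm)}$ and $\Pi_{(j,\pm)}$, $j\ge1$, be the orthogonal projections onto the eigenspaces of $L$ in the first and second subspace, respectively. The construction is covariant under rotations, so they commute with $\Gamma$.

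For $j\ge1$ and a unit eigenvector $z$, we have $\om_j\om_j'=\rho\,Cz\cdot z\sim\rho$. Also $|\ka|^2\le\om_S^2\le|\ka|^2+c_S^2\rho^2$. This gives the stated bounds for $\om_j$ and $\om_j'$, and shows that the optical branches are not affine. An affine acoustic branch would equal $c\rho$ with $c_j<c<c_{j+1}$. Then \eqref{sec} would make $\rho^2$ a constant, which is absurd.

Finally, the equation $LY=\pm i\om_jY$ gives $\om_j|n_s|\le c_s\rho|v_s|$ and $|\ka_1||E|\le\om_j|v_1|+c_1\rho|n_1|$. These imply the bounds on the components.
\end{proof}

\begin{rem}
For an acoustic branch, $\om_j^2\le c_j^2\rho^2+|\ka|^2$ by the min-max principle. Thus $\om_j-c_j\rho$ is positive and tends to zero at both ends of $(0,\infty)$, so $\om_j''$ changes sign.
\end{rem}

\section{Generalized Strichartz estimates}

In this section $\om$ is admissible, $f\in L^2_\la$ with $\norm f_2=1$, and $u=e^{\pm it\om(D)}f$. Let $1_R$ be the indicator of $R\le r\le2R$. The estimates needed later are the following.

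\begin{lem}\label{str}
Let $\theta>0$.

\emph{(a)} If $2<q,p<\infty$, then
\[\norm{r^{1-\frac1q-\frac2p}u}_{L^q_tL^p_xL^2_\sigma}\les[\la]^\theta\om'(\la)^{-\frac1q}\la^{\frac12-\frac1p}.\]

\emph{(b)} If $2\le q,p<\infty$ and $\frac1q+\frac2p<1$, then
\[\norm u_{L^q_tL^p_xL^2_\sigma}\les\om'(\la)^{-\frac1q}\la^{\frac32-\frac3p-\frac1q}.\]

\emph{(c)} Let $u^*(r)=\sup_t|u(t)|_0(r)$. Then $ru^*\les\la^{1/2}$, and for some $\gamma>0$,
\[\norm{1_Ru^*}_{L^3_x}\les[\la]^\theta[R]^{-\gamma}\la^{1/2}.\]

\emph{(d)} For every $w=w(r)\ge0$,
\[\iint w|u|^2\,dx\,dt\les\om'(\la)^{-1}\Big(\int_0^\infty w\,dr+\sup_rrw(r)\Big).\]
\end{lem}

The main result of the section is an estimate on a single shell.

\begin{thm}\label{shell}
Let $Q=\om'(\la)^{\frac1q}\la^{\frac1p-\frac12}\norm{1_Rr^{1-\frac1q-\frac2p}u}_{L^q_tL^p_xL^2_\sigma}$.

\emph{(1)} If $2\le q,p\le\infty$, then $Q\les\min(1,\la R)^{1+\frac1p-\frac1q}$.

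\emph{(2)} If $2<q,p<\infty$ and $\theta>0$, then $Q\les[\la]^\theta[R]^{-\gamma}$ for some $\gamma>0$.
\end{thm}

We use standard facts from \cite{BCR}. Derivatives of semialgebraic functions are semialgebraic. A nonzero analytic semialgebraic function on $(0,\infty)$ has finitely many zeros, and its modulus is comparable to a power of $\rho$ near $0$ and near $\infty$. The sets in a semialgebraic family of subsets of $\R$ have a bounded number of components.

By time reversal we take the sign $+$. We reduce to one dimension as in \cite{GLNW,GHN}. Expand $\hat f(\rho\sigma)=\rho^{-1}\sum h_{lm}(\rho)Y_{lm}(\sigma)$ in spherical harmonics. Then $\sum\norm{h_{lm}}_{L^2(d\rho)}^2\sim1$, and
\begin{equation}\label{harm}
r^2|u|_0^2=\mathrm{const}\sum_{l,m}|T_lh_{lm}|^2,\qquad T_lh(t,r)=\int e^{it\om(\rho)}\psi_l(r\rho)h(\rho)\,d\rho,
\end{equation}
where $\psi_l(z)=(\pi z/2)^{1/2}J_\nu(z)$ and $\nu=l+\frac12$. We have
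\[\psi_l''+\big(1-l(l+1)z^{-2}\big)\psi_l=0,\qquad|\psi_l(z)|\le z,\qquad|\psi_l'(z)|\le1+z.\]
For $z\ge1$ there is the bound $|J_\nu|+|J_\nu'|\les z^{-1/3}(1+z^{-1/3}|z-\nu|)^{-1/4}$, uniformly in $\nu$ (see \cite{Guo,GHN}). Therefore
\begin{equation}\label{bes}
|\psi_l(z)|^2+|\psi_l'(z)|^2\les1+|1-\nu/z|^{-1/2}\qquad(z>0).
\end{equation}

The quantity $Q$ is unchanged by the rescaling that replaces $(\om,\la,R)$ by $(\tilde\om,1,\la R)$, where
\[\tilde\om(\rho)=\frac{\om(\la\rho)}{\la\om'(\la)},\qquad\rho\in[\tfrac12,2].\]
By the facts above, $\tilde\om'\sim1$ uniformly in $\la$. Let $\rho_i$ be the zeros of $\om''$, and let $Z_\eta$ be the $\eta$-neighbourhood of the points $\rho_i/\la$. These zeros have finite order, so for some $A\ge1$ and all $0<\eta<1$,
\begin{equation}\label{loj}
|\tilde\om''(\rho)|\gtrsim[\la]^{-A}\eta^A\qquad\text{on }[\tfrac12,2]\setminus Z_\eta.
\end{equation}
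In the next two lemmas, $T_l$ is defined with $\tilde\om$, the function $h$ is supported in $[\frac12,2]$ with $\norm h_2=1$, and $L^p_r=L^p([R,2R],dr)$. All bounds are uniform in $l$.

\begin{lem}\label{basic}
For $2\le q,p\le\infty$ we have $\norm{T_lh}_{L^q_tL^p_r}\les\min(R^{1/q},R^{1+1/p})$.
\end{lem}

\begin{proof}
For a kernel $m(r,\rho)$, put $T[m]h=\int e^{it\tilde\om}m\,h\,d\rho$. Plancherel's theorem in $t$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{ker}
\norm{T[m]h}_{L^2_tL^2_r}^2\les\sup_\rho\int_R^{2R}|m|^2dr,\qquad\norm{T[m]h}_{L^\infty_tL^\infty_r}^2\le\sup_r\int_{1/2}^2|m|^2d\rho.
\end{equation}
By \eqref{bes}, for measurable $F\subset[R,2R]$ and $F'\subset[\frac12,2]$,
\begin{equation}\label{sets}
\int_F|\psi_l(r\rho)|^2dr\les(R|F|)^{1/2},\qquad\int_{F'}|\psi_l(r\rho)|^2d\rho\les|F'|^{1/2}.
\end{equation}
The same bounds hold for $\psi_l'$.

Let $R\ge1$. The cases $(q,p)=(2,2)$ and $(\infty,\infty)$ follow at once, and $(2,\infty)$ follows by Sobolev embedding in $r$. The case $(\infty,2)$ is conservation of the $L^2$ norm. H\"older's inequality gives the rest. If $R\le1$, then $\norm{\p_rT_lh(\cdot,r)}_{L^q_t}\les1$ for $r\le2R$, and we integrate from $r=0$.
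\end{proof}

\begin{lem}\label{gain}
There is $\gamma_0>0$ such that $\norm{T_lh}^6_{L^6_tL^6_r}\les[\la]^AR^{1-\gamma_0}$ for $R\ge1$.
\end{lem}

\begin{proof}
By Lemma \ref{basic} we may assume that $R$ is large. Put $\eta=R^{-1/(8A+48)}$. Divide $[R,2R]$ into intervals $I$ of length $\ell\sim R^{1/4}$, with left endpoints $r_I$. Define
\[b(r)=\frac{\sqrt{l(l+1)}}r,\qquad b_I=b(r_I),\qquad G_I(\rho)=\tilde\om''+\frac{b_I^2}{\rho^2}\Big(\frac{\tilde\om'}\rho-\tilde\om''\Big).\]
For fixed $\rho$, the function $\psi(r)=\psi_l(r\rho)$ solves
\begin{equation}\label{ode}
\psi''=(b(r)^2-\rho^2)\psi.
\end{equation}
We split the kernel into four regions of pairs $(r,\rho)$, where $I$ is the interval containing $r$. Each region excludes the previous ones. By \eqref{ker}, a piece $m$ of the kernel satisfies
\begin{equation}\label{six}
\norm{T[m]h}^6_{L^6_tL^6_r}\les\Big(\sup_\rho\int|m|^2dr\Big)\Big(\sup_r\int|m|^2d\rho\Big)^2.
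\end{equation}

\textbf{Step 1:} $\rho\in Z_\eta$. Since $|Z_\eta|\les\eta$, \eqref{sets} and \eqref{six} give a contribution $O(R\eta)$.

\textbf{Step 2:} $|\rho-b_I|\le\eta$ or $|G_I(\rho)|\le\eta|\tilde\om''(\rho)|$. Fix $\rho$. The second condition has the form $|1-db_I^2|\le\eta$, with $d$ independent of $I$. So each condition confines $r_I$ to an interval of length $O(\eta R)$. Since $\ell\ll\eta R$, the corresponding $r$ form a set of measure $O(\eta R)$. The contribution is $O(R\eta^{1/2})$.

\textbf{Step 3:} $\rho<b_I-\eta$. We have $b^2-\rho^2\gtrsim\eta$ on an interval of radius $\sim\eta R$ centred at $r$. By \eqref{ode}, comparison with a hyperbolic cosine gives $|\psi(r)|\les R\exp(-c\eta^{3/2}R)$ for some $c>0$. The contribution is $O(1)$.

\textbf{Step 4:} $\rho>b_I+\eta$. Put $k=(\rho^2-b_I^2)^{1/2}\gtrsim\eta^{1/2}$. On $I$ we have $1-\nu/(r\rho)\gtrsim\eta$, so $|\psi|+|\psi'|\les\eta^{-1/4}$ by \eqref{bes}. Thus \eqref{ode} becomes $\psi''+k^2\psi=O(\ell R^{-1}\eta^{-1/4})$. Duhamel's formula and $|\sin kz|\le k|z|$ give, on $I$,
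\[\psi_l(r\rho)=\sum_\pm\alpha_I^\pm(\rho)e^{\pm ik(r-r_I)}+O\big((\eta R)^{-1/4}\big),\qquad|\alpha_I^\pm|\les\eta^{-3/4}.\]
By \eqref{six}, the error contributes $O(R(\eta R)^{-3/2})=O(1)$.

For each $I$, the values of $\rho$ in this region form $O(1)$ intervals, because they are defined semialgebraically in terms of $(\la,b_I,\eta)$. On each interval we use $k$ as the variable and put $\tau(k)=\tilde\om((k^2+b_I^2)^{1/2})$. Differentiation gives $\tau''=G_I(\rho)$. By \eqref{loj} and the exclusion of Step 2,
\[|\tau''|\gtrsim\mu:=[\la]^{-A}\eta^{A+1}.\]
Van der Corput's lemma \cite{Stein} bounds $\int e^{i(t\tau(k)+xk)}dk$ over this interval by $C(\mu|t|)^{-1/2}$. The $TT^*$ argument and the Hardy--Littlewood--Sobolev inequality then give the one-dimensional Strichartz estimate
\[\Big\|\int e^{i(t\tau(k)\pm xk)}g(k)\,dk\Big\|^6_{L^6(\R^2)}\les\mu^{-1}\norm g_2^6\]
for $g$ supported in the interval. We apply it to $g=\alpha_I^\pm hk/\rho$, which has norm $O(\eta^{-3/4})$ in $L^2(dk)$. Summing over the $O(R^{3/4})$ intervals $I$, we get a contribution
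\[O\big([\la]^AR^{3/4}\eta^{-A-6}\big)=O\big([\la]^AR^{7/8}\big).\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{shell}]
Since $q,p\ge2$, we can sum over $l,m$ in \eqref{harm} by Minkowski's inequality. Part (1) is then Lemma \ref{basic}. If $\la R\ge1$, Lemma \ref{gain} gives $Q\les([\la]^A(\la R)^{-\gamma_0})^{1/6}$ at $q=p=6$. Every point $(\frac1q,\frac1p)\in(0,\frac12)^2$ is a convex combination of $(\frac16,\frac16)$, with any sufficiently small weight $\vartheta$, and a point of $[0,\frac12]^2$. Hence $Q\les([\la]^A(\la R)^{-\gamma_0})^{\vartheta/6}$. If $\la R\le1$, part (1) gives $Q\les(\la R)^{1/2}$. Part (2) follows by taking $\vartheta$ small and using $[R]\le[\la][\la R]$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{str}]
For (a) and (b), sum parts (2) and (1) of the theorem, respectively, over dyadic $R$. The first bound in (c) is part (1) with $q=p=\infty$. The time frequencies of $u$ lie in an interval of length $O(\la\om'(\la))$, so Bernstein's inequality gives
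\[u^*(r)\les(\la\om'(\la))^{1/3}\norm{\,|u|_0(r)}_{L^3_t}.\]
The second bound in (c) now follows from part (2) with $q=p=3$.

For (d), by \eqref{harm} and Plancherel's theorem it suffices to bound $\int_0^\infty w|\psi_l(r\rho)|^2dr$. Outside $\nu/2\le r\rho\le2\nu$ we have $|\psi_l|\les1$. On that interval, $\int|\psi_l(r\rho)|^2r^{-1}dr\les1$ by \eqref{bes}.
\end{proof}

\section{Proof of the main theorem}

A $p$-atom is a step function $\sum_k1_{I_k}(t)f_k$, with finitely many disjoint intervals $I_k\subset\R$ and $\sum\norm{f_k}_2^p\le1$. The space $\UU^p$ consists of the $\ell^1$ combinations of $p$-atoms, with the atomic norm. Put
\[\norm F_{\VV^p}=\sup_t\norm{F(t)}_2+\sup_{t_0<\dots<t_m}\Big(\sum_k\norm{F(t_{k+1})-F(t_k)}_2^p\Big)^{1/p}.\]
For $1<p<q<\infty$ one has $\norm F_{\VV^q}\les\norm F_{\UU^q}\le\norm F_{\UU^p}$. If $F$ is continuous and constant near $-\infty$, then also
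\begin{equation}\label{emb}
\norm F_{\UU^q}\les\norm F_{\VV^p};
\end{equation}
see \cite{KT} and \cite[Corollary 2.6]{HHK}. We write $\norm u_{\UU^p_\iota}$ and $\norm u_{\VV^p_\iota}$ for the norms of the profile $F=e^{-it\om_\iota(D)}u$.

Fix $\zeta\in\mathcal S(\R)$ with $\int\zeta=1$ and $\operatorname{supp}\hat\zeta\subset[-1,1]$. For $M>0$, the low and high modulation parts of $u$ are
\[u^{\rm lo}=e^{it\om_\iota(D)}\int\zeta(z)F(t-z/M)\,dz,\qquad u^{\rm hi}=u-u^{\rm lo}.\]

\begin{lem}[Linear estimates]\label{lin}
Let $u$ take values in $L^2_\la$.

\emph{(1)} If $\norm u_{\UU^2_\iota}\le1$, then $u$ and $u^{\rm lo}$ satisfy all the bounds of Lemma \ref{str}. If $\norm u_{\UU^{9/4}_\iota}\le1$, they satisfy \emph{(a)} and \emph{(b)} for $q\ge9/4$.

\emph{(2)} We have $\norm{u^{\rm hi}}_{L^q_tL^2_x}\les M^{-1/q}\norm u_{\VV^q_\iota}$. For Lipschitz $F$, $\norm{u^{\rm hi}}_{L^\infty_tL^2_x}\les M^{-1}\norm{F'}_{L^\infty_tL^2_x}$.

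\emph{(3)} If $F$ is absolutely continuous and constant for $t\le0$ and for $t\ge T$, then
\[\norm F_{\VV^{9/5}}\le\norm{F(0)}_2+2\sup_{\mathfrak a}\Big|\int\langle F',\mathfrak a\rangle_{L^2}\,dt\Big|,\]
where $\mathfrak a$ runs over the $\frac94$-atoms supported in $[0,T]$.
\end{lem}

\begin{proof}
For an atom, (1) follows by summing over its steps. In (c) we bound the supremum over the steps by their $\ell^2$ sum and use Minkowski's inequality. The profile of $u^{\rm lo}$ is an average of translates of $F$, so it inherits the bounds. Part (2) follows from $\int\norm{F(t+z)-F(t)}_2^q\,dt\le|z|\norm F_{\VV^q}^q$ and the mean value inequality. Part (3) is the duality of $\ell^{9/5}$ and $\ell^{9/4}$.
\end{proof}

Let $U\in\HH$ be a solution on $[0,T]$ with values in the Schwartz class. Put $U_{\iota,\la}=P_\la\Pi_\iota U$, extended outside $[0,T]$ by the linear flow. Our resolution norm is
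\[\norm U_{X_T}^2=\sum_{|\beta|\le3}\sum_{\iota,\la}\langle\la\rangle^{20}\norm{\Gamma^\beta U_{\iota,\la}}^2_{\VV^{9/5}_\iota}.\]
In the next two subsections we assume that, for a small $\e>0$,
\begin{equation}\label{boot}
\sup_{0\le t\le T}\norm{U(t)}_{H^{16,3}}+\norm U_{X_T}\le\e.
\end{equation}
No constant depends on $T$. By \eqref{emb},
\begin{equation}\label{U2}
\norm{\Gamma^\beta U_{\iota,\la}}_{\UU^2_\iota}\les\e\langle\la\rangle^{-10}\qquad(|\beta|\le3).
\end{equation}

\subsection{Energy estimates}
Define two functions of $(t,r)$ by
\[\A=\sum_{|\alpha|\le8}|\p^\alpha U|_3,\qquad\D=\sum_{j=0}^3\ \sum_{1\le|\alpha|\le16-j}|\p^\alpha U|_j.\]
Every term of $\D$ contains a spatial derivative. This will compensate for the factor $\om'(\la)^{-1}$ in Lemma \ref{str}(d). By Sobolev embedding, $\A\les\e$.

Suppose that $k\ge2$, $\sum_i|\alpha_i|\le17$ and $1\le\max_i|\alpha_i|\le16-j$. Then at most one $|\alpha_i|$ exceeds $8$, and \eqref{alg} gives
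\begin{equation}\label{prod}
\big|G(U)\,\p^{\alpha_1}U\cdots\p^{\alpha_k}U\big|_j\les\A\D
\end{equation}
for smooth $G$.

\begin{lem}[The weight]\label{weight}
There is a Lipschitz function $w(r)$ such that
\[\A\les\e w,\qquad(1+r)^{-2}\le w\les(1+r)^{-1},\qquad|w'|\le2w,\qquad\int_0^\infty w\,dr\les1.\]
\end{lem}

\begin{proof}
Let $W(r)=\sup_{0\le t\le T}\sum_{|\alpha|\le9}|\p^\alpha U|_3$. By H\"older's inequality, $\int_R^{2R}u^*dr\les\norm{1_Ru^*}_{L^3_x}$. So Lemma \ref{str}(c) and \eqref{U2} give
\[\int_0^\infty W\,dr+\sup_rrW(r)\les\e\sum_\la\langle\la\rangle^{-1}\la^{1/2}[\la]^{1/4}\les\e.\]
Sobolev embedding in $r$ gives $\A(t,r)\les\int_r^{r+1}W$. Hence we can take
\[w(r)=(1+r)^{-2}+\e^{-1}\int_0^\infty e^{-|r-r'|}W(r')\,dr'.\qedhere\]
\end{proof}

\begin{lem}[Morawetz estimate]\label{mor}
We have $\int_0^T\!\int w\D^2\,dx\,dt\les\e^2$. Consequently
\begin{equation}\label{cubic}
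\int_0^T\!\!\int\A\D^2\,dx\,dt\les\e^3.
\end{equation}
\end{lem}

\begin{proof}
All time integrals are over $[0,T]$. Let $K_k^2$ be the sum of $\iint w|\Omega^\beta\p^\alpha U|^2$ over $1\le|\alpha|\le k$, $|\beta|\le3$, $|\alpha|+|\beta|\le16$. Put $K=K_{16}<\infty$, so that $\iint\A\D^2\les\e K^2$. By Lemma \ref{str}(d) and \eqref{U2},
\[K_1\les\e\sum_\la\la\min(1,\la)^{-1/2}\langle\la\rangle^{-10}\les\e.\]
It therefore suffices to prove
\begin{equation}\label{ind}
K_{k+1}^2\les\e^2+K_k^2+\e K^2\qquad(1\le k\le15).
\end{equation}
Fix $|\alpha|=k$ and $|\beta|\le3$ with $|\alpha|+|\beta|\le15$.

\textbf{Step 1:} the commuted equation. Let $\phi=\Omega^\beta\p^\alpha\Phi$. Since $\p_t\Phi=G(U)\p U$, we have $|\phi|_0+|\nabla_{t,x}\phi|_0\les\D$. By \eqref{wave},
\begin{equation}\label{phi}
\p_t^2\phi-\mathbf C\Delta\phi+\mathbf K\phi=\sum h^{ij}(U)\p_i\p_j\phi+\mathcal F,\qquad|\mathcal F|_0\les\A\D.
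\end{equation}
Indeed, \eqref{prod} covers the terms from $\RR$ and those in which part of $\p^\alpha$ falls on $h^{ij}$. In the other commutator terms, $\nabla_{t,x}\nabla\p^\alpha\Phi$ carries at most $|\beta|-1$ rotations, and \eqref{alg} applies.

\textbf{Step 2:} the multiplier. Let $C_0=2\sup(1+r)w$, and put
\[\mu(r)=\int_0^rw+\frac{C_0r}{1+r},\qquad\mathcal M\phi=\mu\,\p_r\phi+\frac\mu r\phi.\]
Lemma \ref{weight} gives
\begin{equation}\label{mu}
\mu+\frac\mu r\les1,\qquad w\le\mu'\les w,\qquad\frac\mu r-\frac{\mu'}2\ge\frac w2,\qquad\Big|\Big(\frac\mu r\Big)'\Big|\les(1+r)^{-2}\le w.
\end{equation}
For $r\le1$, the last bound uses $|\mu''|\les1$. Let $\nabla_\sigma$ be the tangential part of $\nabla$. For each component $\varphi$ of $\phi$, integration by parts gives
\begin{align*}
\int\p_t^2\varphi\,\mathcal M\varphi&=\frac d{dt}\int\p_t\varphi\,\mathcal M\varphi+\int\frac{\mu'}2|\p_t\varphi|^2,\\
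-\int\Delta\varphi\,\mathcal M\varphi&=\int\frac{\mu'}2|\p_r\varphi|^2+\Big(\frac\mu r-\frac{\mu'}2\Big)|\nabla_\sigma\varphi|^2+\Big(\frac\mu r\Big)'\varphi\,\p_r\varphi.
\end{align*}
Since $\mathbf K$ is symmetric,
\[\int\mathbf K\phi\cdot\mathcal M\phi=-\int\frac{\mu'}2\,\mathbf K\phi\cdot\phi.\]

The coefficients $\mu x/r$ and $\mu/r$ of $\mathcal M$ are bounded and Lipschitz, and $|h|+|\nabla_{t,x}h|\les\A$. Summing over $0\le i,j\le3$, we get for each component
\[h^{ij}\p_i\p_j\varphi\,\mathcal M\varphi=\p_i(h^{ij}\p_j\varphi\,\mathcal M\varphi)-\dv\Big(\frac{\mu x}{2r}h^{ij}\p_i\varphi\,\p_j\varphi\Big)+O\big(\A(|\nabla_{t,x}\varphi|^2+|\varphi|^2)\big).\]
Now multiply \eqref{phi} by $\mathcal M\phi$ and integrate. The terms at $t=0$ and $t=T$ are $O(\e^2)$. By \eqref{mu} and the Cauchy--Schwarz inequality,
\begin{equation}\label{nB}
\iint w|\nabla_{t,x}\phi|^2\les\e^2+\iint w|\phi|^2+\iint\A\D^2\les\e^2+K_k^2+\e K^2.
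\end{equation}

\textbf{Step 3:} the components $v_s$ and $E$. Apply the identity $\norm{\nabla Y}_2^2=\norm{\dv Y}_2^2+\norm{\curl Y}_2^2$ to $\sqrt w\,Y$. Since $|w'|\le2w$, we obtain
\[\int w|\nabla Y|^2\les\int w\big(|\dv Y|^2+|\curl Y|^2+|Y|^2\big).\]
Take $Y=\Gamma^\beta\p^\alpha v_s$ and $Y=\Gamma^\beta\p^\alpha E$, and use
\begin{align*}
\dv v_s&=-\p_ty_s-\dv(n_sv_s)/(a_sc_s),&\curl v_s&=-\ka_sB,\\
\dv E&=\ka\cdot y,&\curl E&=-\p_tB.
\end{align*}
The linear terms are controlled by \eqref{nB} and $K_k$. The quadratic term contributes $O(\e^2K^2)$ by \eqref{prod}. This proves \eqref{ind}.
\end{proof}

\begin{lem}[Energy estimate]\label{energy}
For $0\le t\le T$,
\[\norm{U(t)}_{H^{16,3}}\les\norm{U_0}_{H^{16,3}}+\e^{3/2}+\norm U_{X_T}.\]
\end{lem}

\begin{proof}
The norms $\norm{\Gamma^\beta U(t)}_2$ are bounded by $C\norm U_{X_T}$. For the other terms, let $Y=\Gamma^\beta\p^\alpha U$ with $|\alpha|\ge1$, $|\beta|\le3$ and $|\alpha|+|\beta|\le16$. Write \eqref{sym} as $\p_tU=LU+\sum_{i=1}^3M_i(U)\p_iU+\mathcal Q(U)$, where $M_i(0)=0$ and $\mathcal Q$ is quadratic. The operator $L$ commutes with $\Gamma^\beta\p^\alpha$. As in Step 1 above, \eqref{alg} and \eqref{prod} give
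\[\Big|\p_tY-LY-\sum M_i(U)\p_iY\Big|_0\les\A\D.\]
The matrix $A_0(U)$ symmetrizes the principal part. The zero-order part of $L$ is antisymmetric and involves only $v$ and $E$, where $A_0=1$. Since $|\nabla_{t,x}U|\les\A$, we obtain
\[\Big|\frac d{dt}\int A_0(U)Y\cdot Y\,dx\Big|\les\int\A\D^2\,dx,\]
and \eqref{cubic} finishes the proof.
\end{proof}

\subsection{Nonlinear estimates}
By \eqref{eqU}, the profile of $\Gamma^\beta U_{\iota,\la}$ has derivative
\begin{equation}\label{prof}
1_{[0,T]}(t)\,e^{-it\om_\iota(D)}P_\la\Pi_\iota\Gamma^\beta\NN(U).
\end{equation}
In view of Lemma \ref{lin}(3), we must estimate
\[\Lambda=\iint\Gamma^\beta\NN(U)\cdot\overline\Theta\,dx\,dt,\qquad\Theta=e^{it\om_\iota(D)}P_\la\Pi_\iota\mathfrak a,\]
where $|\beta|\le3$ and $\mathfrak a$ is a $\frac94$-atom supported in $[0,T]$. From now on we use Lemma \ref{str} with $\theta=10^{-3}$.

\begin{lem}[High frequencies]\label{high}
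If $\la\ge1$, then $|\Lambda|\les\e^2\la^{-11+1/5}$.
\end{lem}

\begin{proof}
Write $\Theta=\sum_{|\alpha|=11}\p^\alpha\Theta_\alpha$ with $\Theta_\alpha(t)\in L^2_\la$ and $\norm{\Theta_\alpha}_{\UU^{9/4}_\iota}\les\la^{-11}$, and integrate by parts. By \eqref{prod}, $|\p^\alpha\NN(U)|_3\les\A\D$. Hence
\[|\Lambda|\les\norm{\A^{1/2}\D}_{L^2_{t,x}}\norm{r^{2/5}\A}_{L^5_{t,x}}^{1/2}\sum_\alpha\norm{r^{-1/5}\Theta_\alpha}_{L^{5/2}_tL^{5/2}_xL^2_\sigma}.\]
The first factor is $O(\e^{3/2})$ by \eqref{cubic}. By Lemma \ref{str}(a), the last factor is $O(\la^{-11+1/10+\theta})$, and
\[\norm{r^{2/5}\A}_{L^5_{t,x}}\les\e\sum_{\la_1}\langle\la_1\rangle^{-2}[\la_1]^\theta\min(1,\la_1)^{-1/5}\la_1^{3/10}\les\e.\qedhere\]
\end{proof}

\begin{lem}[Low frequencies]\label{low}
If $\la<1$, then $|\Lambda|\les\e^2\la^{1/300}$.
\end{lem}

\begin{proof}
The terms of $\NN$ of order at least three have the form $\nabla(G(n_s)n_s^3)$. By Lemma \ref{str}(b) with $(q,p)=(3,6)$, their contribution is at most
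\[C\norm{\,|U|_3}^3_{L^3_tL^6_x}\norm{\nabla\Theta}_{L^\infty_tL^2_x}\les\e^3\la.\]

In the quadratic terms we expand both factors. Let $u_1$ and $u_2$ be the components of $U_{\iota_1,\la_1}$ and $U_{\iota_2,\la_2}$ that occur in a given term. In the $E$-component of $\NN$, we let $u_1$ be the factor $n_s$. Put $(\iota_3,\la_3)=(\iota,\la)$, and denote the resulting part of $\Lambda$ by $\Lambda(u_1,u_2,\Theta)$. It vanishes unless the two largest of $\la_1,\la_2,\la_3$ are comparable. We claim that
\begin{equation}\label{claim}
|\Lambda(u_1,u_2,\Theta)|\les\e^2\lmin^{1/100}\langle\lmax\rangle^{-1}.
\end{equation}
The lemma follows by summation, since $\lmin^{1/100}\le\prod_i\min(1,\la_i)^{1/300}$.

\textbf{Step 1:} a trilinear estimate. Move any derivative onto $\Theta$. Take $1/p_i=\frac14$ for the lowest frequency and $1/p_i=\frac38$ for the other two. Take $1/q_i=\frac18$ for one factor, which we are free to choose, and $1/q_i=\frac7{16}$ for the other two. The three weights $r^{1-1/q_i-2/p_i}$ have product $1$. So \eqref{alg}, H\"older's inequality and Lemma \ref{str}(a) give
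\begin{equation}\label{tri}
|\Lambda(u_1,u_2,\Theta)|\les\frac{\e^2\lmin^{1/4}\lmax^{1/4}}{\langle\la_1\rangle^{10}\langle\la_2\rangle^{10}}\prod_{i=1}^3[\la_i]^\theta|\om_{\iota_i}'(\la_i)|^{-1/q_i}.
\end{equation}

Let $\la_0\in(0,1)$ be a small constant, fixed in Step 4, and assign $q_i=8$ to the lowest frequency. If $\lmax\ge\la_0$, then \eqref{tri} implies \eqref{claim}, because $\max(\la_1,\la_2)\sim\lmax$. From now on assume $\lmax<\la_0$. Then \eqref{tri} gives the bound
\begin{equation}\label{gen}
\e^2\lmin^{1/8-3\theta}\lmax^{-5/8}.
\end{equation}

\textbf{Step 2:} the null structure. The terms of $\NN$ that are derivatives gain a factor $\la_3$. By Lemma \ref{diag}, the $E$-component gains $\la_3$ if $\iota_3$ is acoustic, and gains $\la_1$ if $\iota_1$ is optical. In all these cases \eqref{gen} improves by a factor $\lmax$, which gives \eqref{claim}.

There remains the $E$-component, with $\iota_1$ acoustic and $\iota_3$ optical. If $\iota_2$ is acoustic, take $q_3=8$ in \eqref{tri}. This gives $\e^2\lmin^{1/8-3\theta}$, which suffices. So we may assume that $\iota_2$ is optical.

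\textbf{Step 3:} the case $\lmin\le\lmax^{7/4}$. Assign $q_i=8$ to the smaller of $\la_2,\la_3$. The larger is comparable to $\lmax$, and $|\om_{\iota_1}'|\sim1$. So \eqref{tri} gives
\[|\Lambda(u_1,u_2,\Theta)|\les\e^2\lmin^{1/8-3\theta}\lmax^{-3/16}\le\e^2\lmin^{1/56-3\theta},\]
which implies \eqref{claim}.

\textbf{Step 4:} the case $\lmin>\lmax^{7/4}$. Now $\lmax^2\le\la_0^{1/4}\la_1$, and the interaction is nonresonant. Decompose each factor at modulation $M=c_1\la_1/10$. The time frequencies $\tau_1$ of $u_1^{\rm lo}$ satisfy
\[c_1\la_1/2-M\le|\tau_1|\le2c_S\la_1+M.\]
The time frequencies $\tau_2,\tau_3$ of $u_2^{\rm lo},\Theta^{\rm lo}$ lie within $M+O(\lmax^2)$ of $\pm|\ka|$. If $\la_0$ is small, then $|\tau_1+\tau_2-\tau_3|\gtrsim\la_1$ for every choice of signs. Thus $\Lambda(u_1^{\rm lo},u_2^{\rm lo},\Theta^{\rm lo})=0$, the time integral being taken over $\R$, and
\begin{equation}\label{split}
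\Lambda(u_1,u_2,\Theta)=\Lambda(u_1^{\rm hi},u_2,\Theta)+\Lambda(u_1^{\rm lo},u_2^{\rm hi},\Theta)+\Lambda(u_1^{\rm lo},u_2^{\rm lo},\Theta^{\rm hi}).
\end{equation}
We estimate $u_1,u_2$ in the angular norm $|\cdot|_3$ and $\Theta$ in $|\cdot|_0$. For optical waves of frequency at most $1$, the constant in Lemma \ref{str}(b) is $O(1)$ when $(q,p)=(4,3)$ or $(\frac83,4)$.

In the last two terms of \eqref{split}, put $u_1^{\rm lo}$ in $L^{12/5}_tL^6_x$, the high modulation factor in $L^3_tL^2_x$, and the remaining factor in $L^4_tL^3_x$. Lemmas \ref{str}(b) and \ref{lin} give the bound
\[C\e^2\la_1^{7/12}M^{-1/3}\les\e^2\la_1^{1/4}.\]

For the first term we use the equation. Since $\iota_1$ is acoustic and $\Pi_{\iota_1}$ is self-adjoint, Lemma \ref{diag} shows that $P_{\la_1}\Pi_{\iota_1}$ gains $\la_1$ on the $E$-component of $\NN$. The other components gain $\la_1$ because they are derivatives. Bernstein's inequality from $L^1$ to $L^2$ then gives, for $|\beta'|\le3$,
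\[\norm{P_{\la_1}\Pi_{\iota_1}\Gamma^{\beta'}\NN(U)}_2\les\la_1^{5/2}\norm{\,|U|_3}_{L^2_x}^2\les\la_1^{5/2}\e^2.\]
By \eqref{prof} and Lemma \ref{lin}(2), $|u_1^{\rm hi}|_3$ is $O(\e\la_1^{3/2})$ in $L^\infty_tL^2_x$ and $O(\e\la_1^{-1/2})$ in $L^2_tL^2_x$. Hence it is $O(\e\la_1^{1/2})$ in $L^4_tL^2_x$. Putting $u_2$ and $\Theta$ in $L^{8/3}_tL^4_x$, we bound the first term by $C\e^2\la_1^{1/2}$.

Altogether $|\Lambda(u_1,u_2,\Theta)|\les\e^2\lmax^{1/4}\le\e^2\lmin^{1/7}$, and \eqref{claim} is proved.
\end{proof}

\subsection{Proof of the theorem}
Lemmas \ref{lin}(3), \ref{high} and \ref{low} give $\norm U_{X_T}\les\norm{U_0}_{H^{16,3}}+\e^2$. Together with Lemma \ref{energy}, this shows that \eqref{boot} implies
\begin{equation}\label{close}
\sup_{0\le t\le T}\norm{U(t)}_{H^{16,3}}+\norm U_{X_T}\le C_1\big(\norm{U_0}_{H^{16,3}}+\e^{3/2}\big).
\end{equation}

We apply the classical theory of symmetrizable hyperbolic systems \cite{Kato} to \eqref{sym}. Small $H^{16}$ data give a unique local solution in $C_tH^{16}$, which continues as long as this norm stays small. Higher Sobolev norms persist. Polynomial weights persist as well, by the same energy estimates, so Schwartz data give Schwartz solutions.

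First let $U_0\in\HH$ be a nonzero Schwartz function. The left side of \eqref{close} is continuous in $T$, because the profiles are $C^1$ in time with values in $H^{10}$. At $T=0$ it is at most $C_1\norm{U_0}_{H^{16,3}}$, after increasing $C_1$. Take $\e=4C_1\norm{U_0}_{H^{16,3}}$. If $\delta$ is small, a continuity argument shows that the solution exists for all $t\ge0$ and satisfies \eqref{boot} for every $T$.

Next, functions with Fourier transform in $C_c^\infty(\R^3\setminus0)$ are dense in $H^{16,3}$. The projection onto $\HH$ preserves this class and is bounded on $H^{16,3}$. So a general $U_0$ is a limit of Schwartz data in $\HH$. The corresponding solutions converge in $C([0,T];L^2)$ for every $T$, by the $L^2$ estimate for differences. The bound \eqref{boot} passes to the limit by weak lower semicontinuity. By uniqueness the limit agrees with the local $C_tH^{16}$ solution, which is therefore global.

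Finally, each profile $e^{-it\om_\iota(D)}\Gamma^\beta U_{\iota,\la}$ has finite $\frac95$-variation on $[0,\infty)$, so it converges as $t\to\infty$. By dominated convergence in $\la$, $e^{-tL}\Gamma^\beta U(t)$ converges in $L^2$ for $|\beta|\le3$. Since $e^{-tL}U(t)$ is bounded in $H^{16,3}$, its limit $U_+$ lies in that space, and interpolation gives convergence in $H^{15,3}$. Negative times follow from the symmetry $(N_s,V_s,E,B)(t)\mapsto(N_s,-V_s,E,-B)(-t)$. This proves Theorem \ref{main}. \qed

\begin{thebibliography}{99}
\bibitem{BRV} J. A. Barcel\'o, A. Ruiz and L. Vega, Weighted estimates for the Helmholtz equation and some applications, J. Funct. Anal. 150 (1997), 356--382.

\bibitem{BCR} J. Bochnak, M. Coste and M.-F. Roy, Real Algebraic Geometry, Springer, 1998.

\bibitem{Deng} Y. Deng, Multispeed Klein--Gordon systems in dimension three, arXiv:1602.01820.

\bibitem{GM} P. Germain and N. Masmoudi, Global existence for the Euler--Maxwell system, Ann. Sci. \'Ec. Norm. Sup\'er. 47 (2014), 469--503.

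\bibitem{GMP} P. Germain, N. Masmoudi and B. Pausader, Nonneutral global solutions for the electron Euler--Poisson system in three dimensions, SIAM J. Math. Anal. 45 (2013), 267--278.

\bibitem{YG} Y. Guo, Smooth irrotational flows in the large to the Euler--Poisson system in $\R^{3+1}$, Comm. Math. Phys. 195 (1998), 249--265.

\bibitem{GIP} Y. Guo, A. D. Ionescu and B. Pausader, Global solutions of the Euler--Maxwell two-fluid system in 3D, Ann. of Math. 183 (2016), 377--498. Section numbers refer to arXiv:1303.1060.

\bibitem{GP} Y. Guo and B. Pausader, Global smooth ion dynamics in the Euler--Poisson system, Comm. Math. Phys. 303 (2011), 89--125.

\bibitem{Guo} Z. Guo, Sharp spherically averaged Strichartz estimates for the Schr\"odinger equation, Nonlinearity 29 (2016), 1668--1686.

\bibitem{GHN} Z. Guo, Z. Hani and K. Nakanishi, Scattering for the 3D Gross--Pitaevskii equation, Comm. Math. Phys. 359 (2018), 265--295.

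\bibitem{GLNW} Z. Guo, S. Lee, K. Nakanishi and C. Wang, Generalized Strichartz estimates and scattering for 3D Zakharov system, Comm. Math. Phys. 331 (2014), 239--259.

\bibitem{GN} Z. Guo and K. Nakanishi, Small energy scattering for the Zakharov system with radial symmetry, Int. Math. Res. Not. (2014), no. 9, 2327--2342.

\bibitem{HHK} M. Hadac, S. Herr and H. Koch, Well-posedness and scattering for the KP-II equation in a critical space, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 917--941.

\bibitem{IPT} M. Ifrim, B. Pineau and D. Tataru, Rough global solutions for 3D gravity waves with nonlocalized data, arXiv:2611.36584.

\bibitem{IT} M. Ifrim and D. Tataru, Global solutions for cubic quasilinear Schr\"odinger flows in two and higher dimensions, arXiv:2404.09970.

\bibitem{Kato} T. Kato, The Cauchy problem for quasi-linear symmetric hyperbolic systems, Arch. Rational Mech. Anal. 58 (1975), 181--205.

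\bibitem{KSS} M. Keel, H. F. Smith and C. D. Sogge, Almost global existence for some semilinear wave equations, J. Anal. Math. 87 (2002), 265--279.

\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega, Small solutions to nonlinear Schr\"odinger equations, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 10 (1993), 255--288.

\bibitem{KT} H. Koch and D. Tataru, Dispersive estimates for principally normal pseudodifferential operators, Comm. Pure Appl. Math. 58 (2005), 217--284.

\bibitem{MS} J. Metcalfe and C. D. Sogge, Long-time existence of quasilinear wave equations exterior to star-shaped obstacles via energy methods, SIAM J. Math. Anal. 38 (2006), 188--209.

\bibitem{Sid} T. C. Sideris, Formation of singularities in three-dimensional compressible fluids, Comm. Math. Phys. 101 (1985), 475--485.

\bibitem{Stein} E. M. Stein, Harmonic Analysis: Real-Variable Methods, Orthogonality, and Oscillatory Integrals, Princeton University Press, 1993.
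\end{thebibliography}

\end{document}
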